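\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[pdfborder={0 0 0}]{hyperref}

\DeclareMathOperator{\cost}{Cost}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\rk}{rk}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{question}[lem]{Question}
\newtheorem{rem}[lem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Cost vs.\ rank gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct a finitely generated residually finite group that has
  cost~$1$, and hence vanishing first $L^2$-Betti number, but positive
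  absolute rank gradient.
\end{abstract}
\maketitle

\section{Introduction}

A finitely generated residually finite group~$\Gamma$ can be examined
through its finite quotients or through all of its measure preserving
actions on probability spaces. Each approach has its own way of
counting generators (the definitions are recalled in
Section~\ref{sec:cost}). The \emph{(absolute) rank
gradient}~$\rg\Gamma$ measures the rank of finite index subgroups
relative to their index. The \emph{cost}~$\cost\Gamma$ measures how
many generators are needed, on average, for the orbit relation of the
most economical free action.

These two numbers are tied to each other and to the first $L^2$-Betti
number:

\begin{thm}[comparison~\protect{\cite[Corollaire~3.23]{gaboriaul2}\cite[Theorem~1]{abertnikolov}}]\label{thm:known}
  If $\Gamma$ is an infinite finitely generated residually finite group
  with profinite completion~$\widehat\Gamma$, then
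  \[ b_1^{(2)}(\Gamma) \leq \cost\Gamma - 1
     \leq \cost(\Gamma\actson\widehat\Gamma) - 1 = \rg\Gamma.
  \]
\end{thm}

Whether equality always holds has been asked repeatedly and in several
forms~\cite[Question~8.2]{gaboriauicm}\cite[Problem~1.5]{osin}%
\cite[Question~1.10]{ershovlueck}\cite[Question~4.2]{luecksurvey}.
Donoso-Echenique and Silva record that no group is known for which one
of the inequalities is strict, and list the equality $\cost\Gamma - 1 =
\rg\Gamma$ as an open question~\cite[Question~1.2]{donososilva}. We
answer this question in the negative:

\begin{thm}[rank gradient gap]\label{mainthm}
  There is an infinite residually finite group~$\Gamma$, generated by
  $53$~elements, such that $\cost\Gamma = 1$ and
  \[ \rk H - 1 \geq \frac{[\Gamma:H]}{204}
  \]
  for all finite index subgroups~$H$ of~$\Gamma$. In particular,
  \[ b_1^{(2)}(\Gamma) = \cost\Gamma - 1 = 0 < \rg\Gamma.
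  \]
\end{thm}

The equality $\cost\Gamma - 1 = \rg\Gamma$ does hold for all groups of
fixed price in the scope of Theorem~\ref{thm:known}, and for
few-relator random groups~\cite[Theorem~A]{donososilva}. In the
negative direction, the closest earlier work is a preprint by
OpenAI~\cite{openai}, which presents a group of cost~$1$ whose
Bernoulli shift has cost greater than~$1$. This does not decide the
question above~\cite[Introduction]{donososilva}: Bernoulli shifts are
the most expensive free actions~\cite{abertweiss}, whereas the
profinite completion is the least expensive profinite action. A lower
bound along one chain of subgroups would not suffice either.
Theorem~\ref{mainthm} requires control over \emph{all} finite quotients.

\begin{cor}
  Let $\Gamma$ be as in Theorem~\ref{mainthm}.
  \begin{enumerate}
  \item The rank gradient of~$\Gamma$ along every chain of finite index
    subgroups is strictly larger than~$b_1^{(2)}(\Gamma)$.
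  \item The residually finite group~$\Gamma$ does not have fixed price.
  \item There are finitely generated residually finite groups of
    cost~$1$ with arbitrarily large rank gradient.
  \end{enumerate}
\end{cor}
\begin{proof}
  The first part is contained in Theorem~\ref{mainthm}, and the second
  follows by combining it with Theorem~\ref{thm:known}. A finite index
  subgroup~$H$ of~$\Gamma$ again has
  cost~$1$~\cite[Theorem~34.1]{kechrismiller}, and
  Theorem~\ref{mainthm} gives $\rg H \geq [\Gamma:H]/204$. This proves
  the third part.
\end{proof}

The group~$\Gamma$ is generated by a free group~$A$ of rank~$51$ and
two further elements $x$ and~$y$. Apart from one relation between $x$
and~$y$, its defining relations identify long words~$g_1,g_2,\dots$
in~$A$ with words in high powers of $x$ and~$y$. The proof has three
parts, each of which builds on earlier ideas.
\begin{itemize}
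\item \emph{Cost.} Our argument resembles the scheme by which L\"oh bounds cost in
  terms of integral foliated simplicial volume~\cite{loehcost}: one
  extracts a small graphing from a family of cells and uses the way the
  cells fit together to show that finitely many translates of one class
  cover a whole orbit. Our cells are relators instead of the simplices
  of a fundamental cycle. Recovering the highest edge of a relator from
  the lower ones is familiar from Bieri--Neumann--Strebel
  theory~\cite{bns}; related arguments for cost appear
  in~\cite{poulinwrobel,openai}.
\item \emph{Rank.} If $A$ acts on a finite $\Gamma$-set with expanding
  orbits, then the relators are of little use for saving generators.
  We show this by combining Stallings foldings~\cite{stallings} with
  small cancellation, in the tradition of Arzhantseva and
  Ol'shanskii~\cite{ao} and of McCammond and Wise~\cite{perimeter}, and
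  with a spectral count of cells. The count handles infinitely many
  relators at once. The interplay between expansion and rank gradient
  goes back to Lackenby~\cite{lackenby}.
\item \emph{Finite quotients.} The same relators force $A$ to act with
  expanding orbits on \emph{every} finite $\Gamma$-set, and $\Gamma$
  nevertheless remains residually finite. Removing finite quotients by
  small cancellation relators in high powers is an idea of
  Pride~\cite{pride}. Inductive constructions that protect a growing
  list of finite quotients are used in~\cite{osin,ershovjaikin}.
\end{itemize}

Our example says nothing about the first inequality in
Theorem~\ref{thm:known}. Moreover, the construction uses infinitely
many relators, and so it does not produce fundamental groups of closed
manifolds. We do not know the answer to the following:

\begin{question}
  Is there an infinite finitely \emph{presented} residually finite
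  group~$\Gamma$ with $\cost\Gamma - 1 < \rg\Gamma$\,?
\end{question}

\subsection*{Organisation of this article}

Section~\ref{sec:cost} recalls rank gradient, cost, and translation
finite extensions. In Section~\ref{sec:edge}, we associate groups with
Schreier graphs and bound their rank from below. The group~$\Gamma$ is
constructed in Section~\ref{sec:proof}, where we prove
Theorem~\ref{mainthm}.

\section{Rank gradient and cost}\label{sec:cost}

Since we will read words as paths, groups act from the right throughout.

\subsection{Rank gradient}

We write $\rk G$ for the least number of generators of a group~$G$.

\begin{defi}[rank gradient~\cite{lackenby}]
  The \emph{rank gradient} of a finitely generated group~$\Gamma$ is
  \[ \rg\Gamma := \inf\Bigl\{ \frac{\rk H - 1}{[\Gamma:H]} \Bigm|
     \text{$H$ is a finite index subgroup of~$\Gamma$}\Bigr\}.
  \]
\end{defi}

By the Schreier index formula, the quotient in this definition does not
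increase when $H$ is replaced by a finite index subgroup of~$H$.

\subsection{Cost of translation finite extensions}

A \emph{standard $\Gamma$-space} is a measure preserving action
of~$\Gamma$ on a standard Borel probability space~$(X,\mu)$. Let $S$ be
its orbit relation and let $R\subset S$ be a measurable subrelation. A
\emph{graphing} of~$R$ is a countable family of measurable isomorphisms
between subsets of~$X$ whose graphs generate~$R$. The
\emph{cost}~$\cost_\mu R$ is the infimum, over all graphings, of the
sum of the measures of the domains. Finally, $\cost\Gamma$ is the
infimum of the costs of the orbit relations of all essentially free
standard $\Gamma$-spaces; it is at least~$1$ if $\Gamma$ is
infinite~\cite{gaboriaucost,kechrismiller}.

\begin{defi}[translation finite extension~\protect{\cite[Section~2.4]{loehcost}}]
  The extension $R\subset S$ is \emph{translation finite} if there is a
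  finite set~$F$ of measurable automorphisms of~$X$ with graphs in~$S$
  such that almost all~$p\in X$ satisfy
  \[ [p]_S = \bigcup_{f,g\in F} f\bigl([g^{-1}(p)]_R\bigr).
  \]
\end{defi}

\begin{lem}[cost estimate~\protect{\cite[Section~2.4]{loehcost}}]\label{lem:transfin}
  If $S$ is ergodic, almost all of its classes are infinite, and
  $R\subset S$ is translation finite, then
  $\cost_\mu S \leq \cost_\mu R + 1$.
\end{lem}

\section{Edge groups of expanders}\label{sec:edge}

We fix an alphabet $\Sigma = \Sigma_0\sqcup\{c\}$ with $|\Sigma_0| =
50$ and let $A$ be the free group on~$\Sigma$.

\subsection{Ramanujan actions}

Graphs are finite and directed, and may have loops and multiple edges.
An edge~$e$ has origin~$o(e)$ and terminus~$t(e)$; paths may cross
edges in either direction. A map of graphs is an \emph{immersion} if
distinct edges with the same image have distinct origins and distinct
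termini. The \emph{adjacency operator}~$T_Z$ of a graph~$Z$ is the
symmetric operator on real functions on the vertices with
\[ \langle T_Z f,f\rangle = 2\cdot\sum_{e} f(o(e))\cdot f(t(e)).
\]

We identify a finite $A$-set~$\Omega$ with its \emph{Schreier graph}.
This graph has vertex set~$\Omega$ and edge set~$\Omega\times\Sigma$,
where $(v,s)$ leads from~$v$ to~$v\cdot s$; it is $102$-regular. We
call $\Omega$ \emph{Ramanujan} if it is transitive and $\langle
T_\Omega f,f\rangle \leq 2\sqrt{101}\cdot\|f\|^2$ for all~$f$ with
sum~$0$.

\begin{thm}[Ramanujan towers~\protect{\cite{lps}\cite[Sections~7.3 and~7.4]{lubotzky}}]\label{thm:lps}
  There is a descending chain~$(A_l)_{l\in\N}$ of finite index normal
  subgroups of~$A$ with trivial intersection such that every~$A/A_l$ is
  Ramanujan.
\end{thm}

This is the construction of Lubotzky, Phillips, and Sarnak for the
prime~$101$. It realises the free group of rank~$(101+1)/2$ as an
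arithmetic group acting simply transitively on the vertices of the
$102$-regular tree, and the~$A_l$ are principal congruence subgroups.

We fix such a chain. A normal subgroup~$K$ of~$A$ is a \emph{congruence
subgroup} if it contains some~$A_l$. In this case, $A/K$ is Ramanujan,
as one sees by pulling back functions to~$A/A_l$.

\begin{lem}[graphs with few branch points]\label{lem:norm}
  Let $\Omega$ be Ramanujan and let $Z\longrightarrow\Omega$ be an
  immersion. If at most $|\Omega|/51$ vertices of~$Z$ have degree at
  least~$3$, then $\|T_Z\|\leq 40$.
\end{lem}
\begin{proof}
  Let $B$ be the set of vertices of degree at least~$3$. We write $T_Z =
  T_0+T_1+T_2$, where $T_j$ accounts for the edges with exactly $j$~ends
  in~$B$. Clearly, $\|T_0\|\leq 2$. The operator~$T_1$ belongs to a
  bipartite graph with degrees at most~$102$ on one side and at most~$2$
  on the other, and so $\|T_1\|\leq\sqrt{204}$.

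  Because $T_2$ is symmetric with non-negative entries, its norm can be
  tested on functions~$f\geq 0$ supported on~$B$. For~$v\in\Omega$, let
  $\overline f(v)$ be the $\ell^2$-norm of the restriction of~$f$ to the
  fibre over~$v$. Then $\|\overline f\| = \|f\|$, and $\overline f$ is
  supported on at most $|\Omega|/51$ points. The edges of~$Z$ above a
  given edge of~$\Omega$ have distinct origins and distinct termini.
  Hence, the Cauchy--Schwarz inequality yields
  \begin{align*}
    \langle T_2 f,f\rangle
    & \leq \langle T_\Omega\overline f,\overline f\rangle
      \leq 2\sqrt{101}\cdot\|\overline f\|^2
         + \frac{102}{|\Omega|}\cdot\Bigl(\sum_{v\in\Omega}\overline f(v)\Bigr)^2
    \\
    & \leq (2\sqrt{101}+2)\cdot\|f\|^2.
  \end{align*}
  Altogether, $\|T_Z\|\leq 4+\sqrt{204}+2\sqrt{101}<40$.
\end{proof}

\subsection{Marked words}

We need relators that have very many subwords of a given length, but
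only short overlaps. A word is \emph{positive} if it contains no
inverses of letters.

\begin{defi}[marked word, admissible sequence]
  Let $1\leq k\leq m$. A \emph{marked word of type~$(k,m)$} is a cyclic
  permutation of a word
  \[ c^k u_1\, c^k u_2\cdots c^k u_M,
  \]
  where $u_1,\dots,u_M$ are distinct non-empty positive words
  over~$\Sigma_0$ of length at most~$m$, and all $50^m$~positive words
  of length~$m$ over~$\Sigma_0$ are among them.

  A sequence~$(g_i)_{i\geq 1}$ of marked words of types~$(k_i,m_i)$ is
  \emph{admissible} if the~$k_i$ are distinct and the numbers $L_i :=
  4\cdot m_i$ satisfy
  \begin{equation}\label{eq:adm}
    L_i^2\cdot(4/5)^{m_i}\leq 10^{-6}\cdot 2^{-i}.
  \end{equation}
\end{defi}

Note that $|g_i|\geq 50\cdot m_i>6\cdot L_i$. A \emph{cyclic subword} of
a word is a subword of one of its cyclic permutations.

\begin{lem}[overlaps]\label{lem:overlap}
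  Let $(g_i)_{i\geq1}$ be admissible. A cyclic subword of~$g_i$ of
  length at least~$L_i$ occurs at no other position of the cyclic
  word~$g_i$ and in no cyclic word~$g_j$ with~$j\neq i$.
\end{lem}
\begin{proof}
  The blocks $c^{k_i}$ and $u_1,\dots,u_M$ of~$g_i$ have length at
  most~$m_i$, so the subword meets at least four consecutive blocks. It
  therefore contains a block~$c^{k_i}$ and one of the
  blocks~$u_1,\dots,u_M$, each together with both neighbouring letters.
  The former determines~$i$ and the latter determines the position.
\end{proof}

\begin{lem}[marked words in cosets]\label{lem:coset}
  Let $K\subset A$ be a normal subgroup of finite index~$q$, let $a\in
  A$, and let $k\geq 1$ with $k\equiv 1\bmod q$. Then, for all large
  enough~$m$, the coset~$aK$ contains a marked word of type~$(k,m)$.
\end{lem}
\begin{proof}
  Let $m>\max(k,2q^2+1)$ and let $g$ be the product, in any order, of
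  the words~$c^ku$, where $u$ ranges over the positive words of
  length~$m$ over~$\Sigma_0$. The elements $c$ and $cs$ with
  $s\in\Sigma_0$ generate the finite group~$A/K$, and hence generate it
  as a monoid. Thus,
  \[ g^{-1}a\equiv cv_1\cdots cv_t \mod K
  \]
  with $0\leq t\leq q$ and positive words~$v_j$ over~$\Sigma_0$ of
  length at most~$1$. Pick $b\in\Sigma_0$ and put $u_j := v_jb^{2jq}$.
  These words are non-empty, shorter than~$m$, and of distinct lengths.
  Moreover, $c^ku_j\equiv cv_j$ modulo~$K$. So $g\cdot c^ku_1\cdots
  c^ku_t$ has the required properties.
\end{proof}

\subsection{Edge groups}

For the rest of Section~\ref{sec:edge}, we fix an admissible
sequence~$(g_i)_{i\geq1}$.

\begin{defi}[edge group]
  Let $\Omega$ be a finite $A$-set. For~$v\in\Omega$, let $g_i(v)$ be
  the word over the alphabet~$\Omega\times\Sigma$ that lists the edges
  of the path that starts at~$v$ and spells~$g_i$. The \emph{edge group}
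  of~$\Omega$ is
  \[ D(\Omega) := \bigl\langle\, \Omega\times\Sigma \bigm|
     g_i(v)\text{ for all $i\geq 1$ and $v\in\Omega$}\,\bigr\rangle.
  \]
\end{defi}

The paths~$g_i(v)$ need not be closed in~$\Omega$. Because $A$ acts by
permutations, the index~$i$, a position in~$g_i$, and the letter
of~$g_i(v)$ at this position together determine~$v$.

\begin{lem}[shortening]\label{lem:dehn}
  Every non-empty reduced word that is trivial in~$D(\Omega)$ has a
  subword~$u$ such that $uu'$ is a cyclic permutation of
  some~$g_i(v)^{\pm1}$, for a word~$u'$ with $|u'|\leq 3L_i-3$.
\end{lem}
\begin{proof}
  By Lemma~\ref{lem:overlap} and the preceding observation, all pieces
  in the relator~$g_i(v)$ are shorter than~$L_i$; there are no overlaps
  with inverses of relators, as the relators are positive. In
  particular, the presentation satisfies~$C'(1/6)$. For such
  presentations, Greendlinger's lemma says that each non-empty reduced
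  word representing~$1$ contains all of a cyclic permutation of a
  relator or its inverse, except for at most three consecutive
  pieces~\cite[proof of Theorem~V.4.4]{ls}\cite[Theorem~9.4]{fans}.
\end{proof}

In particular, $D(\Omega)$ is non-trivial if $\Omega\neq\emptyset$. The
main result of this section is the following bound, which we prove in
Section~\ref{subsec:rankproof}.

\begin{thm}[rank estimate for edge groups]\label{thm:edge}
  If $\Omega$ is Ramanujan and $|\Omega|\geq 408$, then
  \[ \rk D(\Omega) > \frac{|\Omega|}{204}.
  \]
\end{thm}

\subsection{Counting cells}

A \emph{labelled graph} is a graph~$Y$ with a map~$\lambda$ from its
edges to~$\Omega\times\Sigma$. No compatibility at the vertices is
required. Paths in~$Y$ spell words, and so we obtain a homomorphism
$\pi_1(Y)\longrightarrow D(\Omega)$. If $Y$ is connected, its
surjectivity does not depend on the base point. The graph~$Y$ is
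\emph{folded} if distinct edges with the same label have distinct
origins and distinct termini. A \emph{cell of index~$i$} is a closed
path~$C$ in~$Y$ that spells some~$g_i(v)$; we then write $L(C) := L_i$.

Suppose that $Y$ is connected and folded, and that all degrees are at
least~$2$. Then a cell is determined by its index and by its edge at
any one given position. We cut $Y$ into \emph{arcs} at the vertices of
degree at least~$3$, or at one arbitrary vertex if $Y$ is a circle.
Because $\sum_y(\deg y-2) = 2b_1(Y)-2$, the vertices of degree at
least~$3$ have total degree at most~$6b_1(Y)$, and there are at
most~$3b_1(Y)$ arcs. A cell crosses all of its edges forwards, and so it
is, cyclically, a concatenation of whole arcs. We call a cell~$C$
\emph{long} if it runs through an arc of length at least~$4L(C)$, and
\emph{short} otherwise.

\begin{lem}[long and short cells]\label{lem:cells}
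  Let $\Omega$ be Ramanujan and let $d\leq|\Omega|/204$. Let $Y$ be a
  connected folded labelled graph with $b_1(Y)\leq 2d$ in which all
  degrees are at least~$2$.
  \begin{enumerate}
  \item If a cell~$C$ runs through an arc of length at least~$L(C)$,
    then it does so only once, and no other cell runs through this arc.
  \item The short cells of~$Y$ satisfy $\sum_{C\text{ short}}L(C)\leq d/8$.
  \end{enumerate}
\end{lem}
\begin{proof}
  \emph{Proof of~(1).} All passages of cells through the arc have the
  same direction. By Lemma~\ref{lem:overlap}, they belong to cells of
  the same index and take place at the same position. Hence, they all
  coincide.

  \emph{Proof of~(2).} We first split the vertices of~$Y$ so as to
  obtain a graph over~$\Omega$. Let $Z$ have the same edges as~$Y$,
  where $e$ now leads from the pair $(o(e),o(\lambda(e)))$ to the pair
  $(t(e),t(\lambda(e)))$; the vertices of~$Z$ are the pairs that occur
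  in this way. As $Y$ is folded, $\lambda$ defines an immersion
  $Z\longrightarrow\Omega$. At most $6b_1(Y)/3\leq 4d\leq|\Omega|/51$
  vertices of~$Z$ have degree at least~$3$. Thus, $\|T_Z\|\leq 40$ by
  Lemma~\ref{lem:norm}.

  Let $n_i$ be the number of short cells of index~$i$. These cells only
  use arcs of length less than~$4L_i$. There are at most $6d$~arcs, and
  so the arcs in question contain at most~$24L_id$ edges. Let $W$ be the
  set of endpoints of these edges in~$Z$; then $|W|\leq 48L_id$.

  For each positive word~$u$ of length~$m_i$ over~$\Sigma_0$, the
  word~$cuc$ occurs exactly once in the cyclic word~$g_i$. With at most
  one exception, these occurrences do not wrap around the end of~$g_i$.
  The corresponding subpaths of a short cell of index~$i$ are then
  labelled by paths in~$\Omega$. They are therefore paths in~$Z$, of
  length~$m_i+2$ and with both ends in~$W$. Each such path determines
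  the word~$u$, hence the position in~$g_i$, and hence the cell.
  Counting paths, we obtain
  \[ n_i\cdot(50^{m_i}-1)
     \leq \langle T_Z^{m_i+2}1_W,1_W\rangle
     \leq 40^{m_i+2}\cdot 48L_id.
  \]
  Because $40^2\cdot48\cdot 50/49<8\cdot10^4$, condition~\eqref{eq:adm}
  now gives
  \[ \sum_{i\geq1}n_iL_i
     \leq 8\cdot10^4\cdot d\cdot\sum_{i\geq1}L_i^2\cdot(4/5)^{m_i}
     \leq \frac d8.
     \qedhere
  \]
\end{proof}

\subsection{Proof of the rank estimate}\label{subsec:rankproof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
  Let $d := \lfloor|\Omega|/204\rfloor\geq 2$, and assume for a
  contradiction that $D(\Omega)$ is generated by $d$~elements.

  For a finite set~$\cC$ of cells of a connected labelled graph~$Y$, we
  write $Y\cup\cC$ for the $2$-complex obtained by attaching a disc
  along each of them. We call $(Y,\cC)$ a \emph{model} if
  \[ \pi_1(Y)\longrightarrow D(\Omega)\text{ is surjective},
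     \qquad b_1(Y\cup\cC)\leq d,
     \qquad b_1(Y)\leq 2d.
  \]
  The homomorphism on the left always factors through
  $\pi_1(Y\cup\cC)$. Models exist: take a wedge of at most $d$~loops
  that spell generators, and no cells.

  A \emph{fold} identifies two edges that have the same label and the
  same origin or the same terminus; the set~$\cC$ is replaced by its set
  of images. Folds are surjective on fundamental groups~\cite{stallings}
  and thus increase neither $b_1(Y)$ nor~$b_1(Y\cup\cC)$. So folds turn
  models into models. The same holds for deleting a vertex of degree~$1$
  with its edge, which lies on no cell.

  Let $\sigma$ be the least number of edges of a model, and let
  $(Y_0,\cC_0)$ attain it. Then $Y_0$ is folded and, as $D(\Omega)$ is
  non-trivial, all degrees in~$Y_0$ are at least~$2$. We fix a base
  vertex. For every letter $e\in\Omega\times\Sigma$, we choose a reduced
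  loop~$p_e$ at the base vertex that represents~$e$ in~$D(\Omega)$.

  \emph{Attaching cells.} We construct pairs~$(Y_t,\cC_t)$ inductively,
  carrying the loops~$p_e$ along. Suppose that $Y_{t-1}$ is folded and
  that, for some~$e$, the reduced word~$\lambda(p_e)$ is not the single
  letter~$e$. We apply Lemma~\ref{lem:dehn} to the free reduction
  of~$\lambda(p_e)\cdot e^{-1}$ and move the last letter of the
  resulting subword to its complement. This yields a subpath~$p$
  of~$p_e$ and a word~$u'$ with $1\leq|u'|\leq 3L_i$ such that
  $\lambda(p)\cdot u'$ is a cyclic permutation of some~$g_i(v)^{\pm1}$.

  We attach a new segment that spells~$u'$ and leads from the end of~$p$
  to its beginning. Up to rotation and orientation, $p$ and this segment
  form a cell~$C_t$ of index~$i$, which we add to~$\cC_{t-1}$. This
  raises the first Betti number of the graph by~$1$ and does not change
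  the homotopy type of the $2$-complex. We then fold as often as
  possible and call the result~$(Y_t,\cC_t)$. All degrees in~$Y_t$ are
  again at least~$2$: before folding, every vertex has two incident edge
  ends that differ in label or direction, and these are never
  identified.

  In~$p_e$, we replace $p$ by the reverse of the new segment, and then we
  reduce the images of all loops in~$Y_t$. As $|g_i|>6L_i$, the total
  length of the loops drops. Hence, the process stops. The final graph
  has a loop edge with label~$e$ for every $e\in\Omega\times\Sigma$, so
  its first Betti number is at least $51\cdot|\Omega|>2d$.

  To reach a contradiction, we establish two facts for every~$t$:
  \begin{enumerate}
  \item\label{item:size} The graph~$Y_t$ has at most
    $\sigma+3\sum_{C\in\cC_t}L(C)$ edges.
  \item\label{item:gap} If $(Y_t,\cC_t)$ is a model, then
    $b_1(Y_t)\leq 3d/2$.
  \end{enumerate}

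  \emph{Proof of~(\ref{item:size}).} For~$j\leq t$, let $I_j$ be the
  image of~$Y_j$ in~$Y_t$. Then $I_0$ has at most $\sigma$~edges, and
  $I_j$ arises from~$I_{j-1}$ by adding at most~$3L(C_j)$ edges, all of
  which lie on the image of~$C_j$. If this image agrees, as a cell
  of~$Y_t$, with the image of one of~$C_1,\dots,C_{j-1}$, then $I_j =
  I_{j-1}$. So each cell in~$\cC_t$ contributes at most once.

  \emph{Proof of~(\ref{item:gap}).} Let $\ell$ and $s$ be the sums of
  the numbers~$L(C)$ over the long and the short cells in~$\cC_t$,
  respectively. For every long cell~$C\in\cC_t$, we choose an arc of
  length at least~$4L(C)$ on~$C$, and we delete both $C$ and the interior
  of this arc. By the first part of Lemma~\ref{lem:cells}, the chosen
  arcs are free faces of~$Y_t\cup\cC_t$. What remains is therefore a
  deformation retract, and thus again a model. The minimality
  of~$\sigma$ and fact~(\ref{item:size}) show that
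  \[ \sigma\leq\sigma+3\cdot(\ell+s)-4\cdot\ell,
  \]
  that is, $\ell\leq 3s$. The second part of Lemma~\ref{lem:cells} gives
  $|\cC_t|\leq\ell+s\leq 4s\leq d/2$. Consequently,
  \[ b_1(Y_t)\leq b_1(Y_t\cup\cC_t)+|\cC_t|\leq \frac{3d}2.
  \]

  \emph{Conclusion of proof.} If $(Y_{t-1},\cC_{t-1})$ is a model, then
  fact~(\ref{item:gap}) yields $b_1(Y_t)\leq 3d/2+1\leq 2d$. The other
  two conditions on models are preserved by the construction. By
  induction, all pairs~$(Y_t,\cC_t)$ are models. This is impossible for
  the final one.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}\label{sec:proof}

\subsection{Setup}\label{subsec:setup}

We work in the free product $G := A*\langle x\rangle*\langle y\rangle$
of $A$ and two infinite cyclic groups, with the following notation:
\begin{itemize}
\item For~$N\geq1$, let
  \[ w(N) := x^{N}y^N\cdot x^{2N}y^N\cdots x^{49N}y^N\cdot x^{-1225N}y^N.
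  \]
  Because $1+\dots+49 = 1225$, the exponent sum of~$x$ in this word
  is~$0$.
\item Let $N_0 := 1$, let $N_1,N_2,\dots$ be integers with
  $N_i>1225\cdot N_{i-1}$, and let $g_1,g_2,\dots\in A\setminus\{1\}$.
  These will be chosen in Lemma~\ref{lem:choice}.
\item Let $r_0 := w(1)$ and $r_i := w(N_i)\cdot g_i^{-1}$ for~$i\geq1$.
  We put
  \[ \Gamma_j := G/\ncl{r_0,\dots,r_j}
     \qquad\text{and}\qquad
     \Gamma := G/\ncl{r_0,r_1,\dots}.
  \]
\item Let $\chi\colon\Gamma\longrightarrow\Z$ be the homomorphism that
  sends $x$ to~$1$ and vanishes on $y$ and on~$A$.
\item A homomorphism from $G$, $\Gamma_j$, or $\Gamma$ to a finite group
  is a \emph{congruence homomorphism} if the kernel of the induced
  homomorphism on~$A$ is a congruence subgroup. Finite products of
  congruence homomorphisms are congruence homomorphisms.
\end{itemize}

\subsection{Controlling the finite quotients}

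We use small cancellation theory over free products~\cite[Section~V.9]{ls},
where lengths are counted in syllables.

\begin{thm}[small cancellation over free products]\label{thm:sc}
  Let $\mathcal R$ be a symmetrised subset of a free product~$P$ that
  satisfies~$C'(1/20)$.
  \begin{enumerate}
  \item The normal form of each non-trivial element
    of~$\ncl{\mathcal R}$ contains a subword of some~$r\in\mathcal R$ of
    length greater than~$17/20\cdot|r|$~\cite[Theorem~V.9.3]{ls}.
  \item If $P$ has finitely many factors, each of them finite or
    infinite cyclic, and if $\mathcal R$ is the symmetrisation of a
    finite set, then $P/\ncl{\mathcal R}$ is residually finite.
  \end{enumerate}
\end{thm}

Indeed, the group in the second part is hyperbolic~\cite{pankratev} and
acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube
complex~\cite{martinsteenbock}. By Agol's theorem~\cite{agol}, it is
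virtually special and thus residually finite.

\begin{lem}\label{lem:separate}
  In the situation of Setup~\ref{subsec:setup}, the canonical
  homomorphism $A\longrightarrow\Gamma$ is injective. Moreover, every
  non-trivial element of~$\Gamma_j$ has non-trivial image under some
  congruence homomorphism on~$\Gamma_j$.
\end{lem}
\begin{proof}
  The relators are cyclically reduced and have $100$ or $101$~syllables.
  Among any three cyclically consecutive syllables there is a power
  of~$x$. The exponents of the $x$-syllables of $r_0,r_1,\dots$ have
  pairwise distinct absolute values, and so one complete $x$-syllable
  determines the relator, the orientation, and the position. Hence,
  pieces have at most four syllables, and the symmetrisation
  of~$\{r_0,r_1,\dots\}$ satisfies~$C'(1/20)$. By
  Theorem~\ref{thm:sc}, no non-trivial element of~$A$ becomes trivial
  in~$\Gamma$.

  Let $u\in G$ represent a non-trivial element of~$\Gamma_j$, with as
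  few syllables as possible. We choose~$l$ such that the finite set
  consisting of $1,g_1^{\pm1},\dots,g_j^{\pm1}$ and of the
  $A$-syllables of~$u$ injects into~$A/A_l$. Let $\overline u$ and
  $\overline r_i$ denote the images in $P := (A/A_l)*\langle
  x\rangle*\langle y\rangle$. No syllable disappears, and so
  $\overline r_0,\dots,\overline r_j$ satisfy~$C'(1/20)$ for the same
  reason as before.

  Assume that $\overline u\in\ncl{\overline r_0,\dots,\overline r_j}$.
  By Theorem~\ref{thm:sc}, $\overline u$ then contains $80$~cyclically
  consecutive complete syllables of some~$\overline r_i^{\,\pm1}$. By the
  choice of~$l$, the word~$u$ contains the corresponding $80$~syllables
  of~$r_i^{\pm1}$. Replacing them by the inverse of the at most
  $21$~remaining ones shortens~$u$, which is a contradiction.

  So $\overline u$ is non-trivial in the quotient $P/\ncl{\overline
  r_0,\dots,\overline r_j}$ of~$\Gamma_j$. This quotient is residually
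  finite by Theorem~\ref{thm:sc}, and each of its finite quotients
  defines a congruence homomorphism on~$\Gamma_j$.
\end{proof}

\begin{lem}[choice of the relators]\label{lem:choice}
  In Setup~\ref{subsec:setup}, the~$N_i$ and the~$g_i$ can be chosen
  such that the following hold:
  \begin{enumerate}
  \item The sequence~$(g_i)_{i\geq1}$ is admissible, and each letter
    of~$\Sigma$ is the last letter of one of~$g_1,\dots,g_{51}$.
  \item The group~$\Gamma$ is residually finite.
  \item Every homomorphism from~$\Gamma$ to a finite group is a
    congruence homomorphism.
  \end{enumerate}
\end{lem}
\begin{proof}
  The finite index normal subgroups of~$A$ that are not congruence
  subgroups form a countable set. It is non-empty, because large cyclic
  quotients of~$A$ are not Ramanujan. Let $K_1,K_2,\dots$ be a list in
  which each of these subgroups occurs infinitely often.

  Along with the relators, we construct congruence homomorphisms
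  $\pi_i\colon G\longrightarrow P_i$ that factor through~$\Gamma_i$ and
  have decreasing kernels. Let $\pi_0$ be trivial. In step~$i\geq1$, we
  proceed as follows:
  \begin{itemize}
  \item We pick~$l$ with $A_l\subset\ker\pi_{i-1}$. As $K_i$ is not a
    congruence subgroup, there is an element $a\in A_l\setminus K_i$.
    Lemma~\ref{lem:coset}, applied to the coset~$a\cdot(A_l\cap K_i)$,
    provides a marked word
    \[ g_i\in A_l\setminus K_i
    \]
    of some type~$(k_i,m_i)$, where $k_i$ exceeds $k_1,\dots,k_{i-1}$
    and $m_i$ is large enough for~\eqref{eq:adm}. If $i\leq51$, we
    permute~$g_i$ cyclically so that it ends in the $i$-th letter
    of~$\Sigma$. Because $A_l$ and $K_i$ are normal, we still have
    $g_i\in A_l\setminus K_i$.
  \item We let $N_i>1225\cdot N_{i-1}$ be a multiple of
    $i!\cdot|P_{i-1}|$. Then $\pi_{i-1}$ kills both $w(N_i)$ and~$g_i$,
    and so it factors through~$\Gamma_i$.
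  \item We let $\pi_i$ be the product of~$\pi_{i-1}$ and finitely many
    congruence homomorphisms on~$\Gamma_i$ that together detect all
    non-trivial elements of~$\Gamma_i$ of word length at most~$i$ with
    respect to~$\Sigma\cup\{x,y\}$. These exist by
    Lemma~\ref{lem:separate}, whose statement on~$\Gamma_i$ only involves
    $r_0,\dots,r_i$.
  \end{itemize}

  The first property holds by construction. Each~$\pi_j$ factors
  through~$\Gamma$, since $r_i\in\ker\pi_{i-1}\subset\ker\pi_j$ for
  all~$i>j$. A word of length~$j$ that is non-trivial in~$\Gamma$ is
  non-trivial in~$\Gamma_j$, and hence is detected by~$\pi_j$. This
  proves the second property.

  Finally, let $\pi$ be a homomorphism from~$\Gamma$ to a finite group,
  and let $K := A\cap\ker\pi$. For all large~$i$, we have
  $\pi(x)^{N_i} = \pi(y)^{N_i} = 1$, and so $g_i = w(N_i)$ lies in~$K$.
  As $g_i\notin K_i$, the subgroup~$K$ occurs only finitely often in our
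  list. Therefore, $K$ is a congruence subgroup.
\end{proof}

From now on, $\Gamma$ is the group given by Lemma~\ref{lem:choice}, and
edge groups are formed with respect to its sequence~$(g_i)_{i\geq1}$.

\subsection{Passing to edge groups}

\begin{lem}\label{lem:rank}
  Every finite index subgroup~$H$ of~$\Gamma$ satisfies
  \[ \rk H-1\geq\frac{[\Gamma:H]}{204}.
  \]
\end{lem}
\begin{proof}
  Let $N\geq1$. Because $\Gamma$ is residually finite and contains the
  infinite group~$A$, there is a finite index normal subgroup~$H'$
  of~$\Gamma$ with
  \[ H'\subset H\cap\chi^{-1}(N\Z)
     \qquad\text{and}\qquad
     [A:A\cap H']\geq408.
  \]
  Let $\Omega := H'\backslash\Gamma$. Each $A$-orbit in~$\Omega$ is
  isomorphic to~$A/(A\cap H')$, which is Ramanujan by
  Lemma~\ref{lem:choice}. The group~$D(\Omega)$ is the free product of
  the edge groups of these orbits. Rank is additive under free products
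  by Grushko's theorem, and so Theorem~\ref{thm:edge} shows that
  \[ \rk D(\Omega)\geq\frac{|\Omega|}{204}.
  \]

  Now consider the covering of the presentation complex of~$\Gamma$ that
  corresponds to~$H'$. Its vertex set is~$\Omega$. We send each
  $\Sigma$-edge to the corresponding generator of~$D(\Omega)$, and all
  $x$-edges and $y$-edges to~$1$. The boundary of a $2$-cell is then
  mapped to the empty word or to some~$g_i(v)^{-1}$. Hence, we obtain a
  homomorphism $\varphi\colon H'\longrightarrow D(\Omega)$.

  Every $\langle x\rangle$-orbit in~$\Omega$ has at least $N$~points.
  We choose a spanning tree of $x$-edges in each such orbit and extend
  these trees to a spanning tree~$T$ of the $1$-skeleton. Then $T$
  contains at most $|\Omega|/N-1$ edges with labels in~$\Sigma$. These
  edges and~$\varphi(H')$ generate~$D(\Omega)$: any other $\Sigma$-edge
  can be completed to a based loop by paths in~$T$. Therefore,
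  \[ \rk D(\Omega)\leq\rk H'-1+\frac{|\Omega|}N.
  \]
  With the Schreier index formula, we conclude that
  \[ \frac{\rk H-1}{[\Gamma:H]}
     \geq\frac{\rk H'-1}{|\Omega|}
     \geq\frac1{204}-\frac1N.
  \]
  The claim follows because $N$ was arbitrary.
\end{proof}

\subsection{A cheap translation finite subrelation}

The expansion forced on finite actions does not extend to standard
$\Gamma$-spaces. There, we can introduce a height function along the
$A$-orbits, and the relators become useful.

\begin{lem}\label{lem:cheap}
  We have $\cost\Gamma = 1$.
\end{lem}
\begin{proof}
  Let $\ell := \max(|g_1|,\dots,|g_{51}|)$ and let $N>\max(1225,\ell)$.
  We identify $\Z/N$ with~$\{0,\dots,N-1\}$.

  \emph{The action.} Consider the space of all maps
  $h\colon\Gamma\longrightarrow\Z/N$ with $h(\gamma s) = h(\gamma)+1$
  for all $\gamma\in\Gamma$ and~$s\in\Sigma$. Because the free group~$A$
  embeds into~$\Gamma$, such a map is obtained by freely choosing one
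  value on each coset~$\gamma A$. Choosing these values independently
  and uniformly defines a probability measure that is invariant under
  the action $(h\cdot\gamma)(\delta) := h(\gamma\delta)$.

  We form the product of this space with~$\Z/N$, on which $\Gamma$ acts
  through~$\chi$, and with a Bernoulli shift of~$\Gamma$. Let $(X,\mu)$
  be an essentially free ergodic component of the product and let $S$ be
  its orbit relation. The $\Z/N$-coordinate and the evaluation~$h\mapsto
  h(1)$ give measurable maps $\xi,\eta\colon X\longrightarrow\Z/N$ with
  \[ \xi(p\cdot\gamma) = \xi(p)+\chi(\gamma)
     \qquad\text{and}\qquad
     \eta(p\cdot s) = \eta(p)+1
  \]
  for all $p\in X$, $\gamma\in\Gamma$, and~$s\in\Sigma$. In particular,
  all fibres of $\xi$ and of~$\eta$ have measure~$1/N$.

  \emph{The subrelation.} For~$p\in X$, we write $\overline p := p\cdot
  x^{-\xi(p)}$. Moreover, we set
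  \[ X_x := \{\xi = N-1\},\quad
     X_y := \{\xi<1225\},\quad
     X_s := \{\eta<\ell\}\ \text{ for $s\in\Sigma$}.
  \]
  Let $R\subset S$ be generated by the pairs $(\overline p,\overline{p\cdot
  z})$ with $z\in\Sigma\cup\{x,y\}$ and~$p\in X_z$. On each fibre
  of~$\xi$, both $p\mapsto\overline p$ and $p\mapsto\overline{p\cdot z}$
  are translations by fixed group elements. Splitting the sets~$X_z$
  along these fibres thus gives a graphing of~$R$, which shows that
  \[ \cost_\mu R\leq\sum_z\mu(X_z) = \frac{1226+51\cdot\ell}N.
  \]

  \emph{Translation finiteness.} We call $(p,\gamma)\in X\times\Gamma$
  \emph{realised} if $\overline p\sim_R\overline{p\cdot\gamma}$. This
  property is preserved under concatenation and inversion. We claim that
  $(p,z)$ is realised for all~$p\in X$ and all generators~$z$:
  \begin{itemize}
  \item Let $z = x$. If $p\in X_x$, the claim holds by definition
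    of~$R$. Otherwise, $\overline{p\cdot x} = \overline p$.
  \item Let $z = y$. We argue by induction on~$t := \xi(p)$, the case
    $t<1225$ being clear. If $t\geq1225$, we consider the closed path in
    the orbit of~$p$ that spells the relator~$w(1)$ and whose $49$-th
    $y$-step starts at~$p$. All other $y$-steps start at points where
    $\xi$ takes a value in $\{t-1225,\dots,t-1\}$. So all other steps of
    this closed path are realised, and hence so is~$(p,y)$.
  \item Let $z = s\in\Sigma$. We argue by induction on~$t := \eta(p)$,
    the case $t<\ell$ being clear. If $t\geq\ell$, we choose $i\leq51$
    with $g_i = g\cdot s$ for a positive word~$g$, and we put $p' :=
    p\cdot g^{-1}$. The steps of the path from~$p'$ to~$p$ that
    spells~$g$ start at points where $\eta$ takes the values
    $t-|g|,\dots,t-1$. Thus, $(p',g)$ is realised. Also $(p',g_i)$ is
    realised, because $g_i = w(N_i)$ is a word in $x$ and~$y$. It
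    follows that $(p,s)$ is realised.
  \end{itemize}
  Hence, all pairs in~$X\times\Gamma$ are realised, which means that
  \[ p\cdot\Gamma = \bigcup_{j=0}^{N-1}\,[\,\overline p\,]_R\cdot x^j
  \]
  for all~$p\in X$. The translations by $x^0,\dots,x^{N-1}$ therefore
  witness that $R\subset S$ is translation finite. By
  Lemma~\ref{lem:transfin},
  \[ 1\leq\cost\Gamma\leq\cost_\mu S\leq 1+\frac{1226+51\cdot\ell}N.
  \]
  Since $\ell$ does not depend on~$N$, we obtain $\cost\Gamma = 1$.
\end{proof}

\begin{rem}
  The proof shows that $R$ is the restriction of~$S$ to the complete
  section~$\{\xi = 0\}$, extended trivially to~$X$. For translation
  finite extensions of this kind, Lemma~\ref{lem:transfin} also follows
  from Gaboriau's induction formula~\cite[Proposition~II.6]{gaboriaucost}.
\end{rem}

\subsection{Putting it all together}

The group~$\Gamma$ is generated by the $53$~elements
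of~$\Sigma\cup\{x,y\}$. It is infinite by Lemma~\ref{lem:separate} and
residually finite by Lemma~\ref{lem:choice}. Lemma~\ref{lem:rank} is
the asserted bound for the rank of its finite index subgroups, and
Lemma~\ref{lem:cheap} computes its cost. Together with
Theorem~\ref{thm:known}, this gives
\[ b_1^{(2)}(\Gamma) = \cost\Gamma-1 = 0<\frac1{204}\leq\rg\Gamma,
\]
and Theorem~\ref{mainthm} is proved.

\end{document}
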